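\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Ex}{Example}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Isom}{Isom}

\title{Global normal forms for geodesically equivalent metrics\\ on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We solve the Beltrami problem on closed manifolds of arbitrary dimension and signature. On the universal cover, every pair of smooth geodesically equivalent metrics is given by one explicit formula, on a product of spheres, a Euclidean space and a factor that accounts for affine equivalence. As an application, we characterise the closed manifolds that carry geodesically, but not affinely, equivalent metrics.
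\end{abstract}

\section{Introduction}

\subsection{Definition and history}

Metrics $g$ and $\bar g$ on a manifold $M^n$ are called \emph{geodesically equivalent} if their geodesics coincide as unparameterised curves, and \emph{affinely equivalent} if their Levi-Civita connections coincide. All metrics in this paper are $C^\infty$ and may have any signature.

Beltrami \cite{Bel} asked for a description of geodesically equivalent metrics. Near a generic point the answer is known. It is due to Dini \cite{Dini} and Levi-Civita \cite{LC} for Riemannian metrics, and to Bolsinov and Matveev \cite{BM} in general; the affinely equivalent case was treated by Boubel \cite{Bou}. In \cite[\S1.4]{BM} the global structure and the possible topology of the manifold are proposed as the next goals. This paper treats the

\medskip
\noindent{\bf Global Beltrami Problem.} \emph{Find all geodesically equivalent metrics on closed manifolds.}
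\medskip

The answer was known for surfaces, see \cite{BMF} for Riemannian and \cite{M12} for Lorentzian metrics. In higher dimensions, Riemannian pairs with simple spectrum at some point are closely related to the Liouville manifolds of Kiyohara \cite{Kiy}, and their singular points are described in \cite{M06}. For general Riemannian pairs, Matveev found the possible topology in dimension three \cite{M03a} and obstructions in all dimensions \cite{M03b}. The analogous problem for definite K\"ahler metrics is solved in \cite{ACGT}.

For indefinite metrics on closed manifolds, non-real eigenvalues are constant \cite{BM}, and Lorentzian projective vector fields are affine \cite{BMR}. The obstacle to a classification is the set of points where eigenvalues collide. Such points have been studied in dimension two \cite{AB} and under regularity assumptions \cite{BKM1,BKM2}, and locally they are of many kinds. We show that only three kinds survive on a closed manifold, and then assemble the manifold from them. No genericity, analyticity or geodesic completeness is assumed. As in the local theory, affine equivalence enters the answer as a free ingredient; we do not classify parallel tensors.

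\subsection{Splitting, gluing and the basic blocks}

Put $L=|\det\bar g/\det g|^{1/(n+1)}\,\bar g^{-1}g$, so that $\bar g=|\det L|^{-1}g(L^{-1}\cdot,\cdot)$. The metrics are geodesically equivalent if and only if
\begin{equation}\label{main}
\nabla_vL=v\otimes\Lambda^\flat+\Lambda\otimes v^\flat,\qquad \Lambda=\tfrac12\operatorname{grad}\tr L,
\end{equation}
see \cite{BM}. They are affinely equivalent if and only if, in addition, $\tr L$ is constant. By a \emph{pair} we mean a metric $g$ with a selfadjoint solution $L$ of \eqref{main}. We allow $L$ to be degenerate, since a constant can be added to it. We write $\chi=\det(t-L)$, and $gT(L)$ for $g(T(L)\cdot,\cdot)$.

\begin{Th}[Splitting and gluing \cite{BMs}]\label{split}
Let $(h_1,L_1)$ and $(h_2,L_2)$ be pairs whose characteristic polynomials $\chi_1,\chi_2$ have no common roots. Then
\[
g=h_1\chi_2(L_1)+h_2\chi_1(L_2),\qquad L=L_1\oplus L_2
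\]
is a pair on the product manifold. Conversely, if $\chi=\chi_1\chi_2$ near a point, with smooth real monic factors without common roots, then $(g,L)$ has this form near that point.
\end{Th}

Thus every real eigenvalue of $L(q)$ determines a factor near $q$, which we call its \emph{block}. We need four types of blocks.

\smallskip
\emph{Parallel blocks.} These are the pairs with $\nabla L=0$.

\smallskip
\emph{Crossing blocks.} Fix $k\ge0$, $c\in\R$, $\varepsilon=\pm1$ and a smooth function $\lambda(u)$. The coordinates are $u$ and the coefficients of $y=\sum_{j<k}y_j(t-c)^j$. The form $V=du+(t-\lambda)\,dy$ identifies each tangent space with $\R[t]/(\chi)$, where $\chi=(t-c)^k(t-\lambda)$. Put
\begin{equation}\label{cross}
V\circ L=tV,\qquad g=\varepsilon\sum\Res\frac{V^2}{\chi},
\end{equation}
the sum being over the roots of $\chi$. Where $\lambda=c$, the operator $L$ is one Jordan block of size $k+1$. For $k=0$ we get $g=\varepsilon\,du^2$. For $k=1$ and $c=0$ we get $g=\varepsilon(2\,du\,dy-\lambda\,dy^2)$, a Killing horizon in Eddington--Finkelstein coordinates.

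\smallskip
\emph{Polar and focal blocks.} Let $z\in\R^{k+1}$, $s\in\R$, and start from one of the flat pairs
\[
g_0=\pm|dz|^2,\quad L=a\pm zz^\top\qquad\text{or}\qquad g_0=ds^2+|dz|^2,\quad L=a+\begin{pmatrix}2s&z^\top\\ z&0\end{pmatrix}.
\]
Let $f$ be a smooth function with a simple zero at $a$. Near the origin put $g=g_0\varphi(L)$ with $\varphi(t)=4(t-a)/f(t)$; this is smooth because $L$ is a symmetric matrix. The first block is \emph{polar} and has one non-constant eigenvalue. The second is \emph{focal} and has two, $\lambda_1\le a\le\lambda_2$. With $p=\prod(t-\lambda_i)$ and $\omega=z/|z|\in S^k$, both read
\begin{equation}\label{polar}
g=\sum_i\frac{p'(\lambda_i)}{f(\lambda_i)}\,d\lambda_i^2-\frac{4p(a)}{f'(a)}\,|d\omega|^2 .
\end{equation}
They satisfy \eqref{main} by Theorem \ref{split} and continuity.

\subsection{Canonical forms on closed manifolds}

A \emph{model} is built from the following data.

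\begin{enumerate}
\item[(D1)] For $i=1,\dots,\ell$, a sign $\varepsilon_i$ and a smooth non-constant function $\lambda_i(x_i)$ on $J_i$. Either $J_i$ is a compact interval, or $J_i=\R$ and $\lambda_i$ is periodic. We require $\max\lambda_i\le\min\lambda_{i+1}$.

The value $a$ of $\lambda_i$ at an endpoint is an \emph{end value}. It is not taken inside $J_i$. Near the endpoint, $\varepsilon_i\lambda_i'^2=f(\lambda_i)$ for a smooth $f$ with a simple zero at $a$, and $b_a=f'(a)$ depends only on $a$.

If $\max\lambda_i=\min\lambda_{i+1}=a$, we call $a$ \emph{focal}. Then $a$ is an end value of both functions, and all endpoints with value $a$ give the same Taylor series of $f$ at $a$.

\item[(D2)] For each end value $a$, an integer $k_a$, with $k_a\ge0$ if $a$ is focal and $k_a\ge1$ otherwise.

\item[(D3)] Finitely many \emph{crossing values} $c$. Each is a value of some $\lambda_i$ and is not an end value, so $i=i(c)$ is unique. Each comes with an integer $k_c\ge1$ and a smooth function $\theta_c$ on $J_i$, with $\theta_c^2=1$ near $\lambda_i^{-1}(c)$ and $\theta_c=0$ near the endpoints.

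\item[(D4)] A simply connected manifold $N$, possibly a point, with a parallel pair $(h,A)$. No eigenvalue of $A$ is a value of any $\lambda_i$.
\end{enumerate}

Let $\Sigma$ be obtained from $\prod_iJ_i\times\prod_aS^{k_a}$ by collapsing $S^{k_a}$ wherever some $\lambda_i$ equals $a$. The coordinates $z$ and $(s,z)$ of the polar and focal blocks make $\Sigma$ a smooth manifold. Let $\omega_a\in S^{k_a}$ and $y_c\in\R[t]/(t-c)^{k_c}$, and put
\[
p=\prod_i(t-\lambda_i),\qquad \nu=\prod_c(t-c)^{k_c},\qquad Z_c=dy_c+\frac{\theta_c\,dx_{i(c)}}{t-\lambda_{i(c)}} .
\]
The model is $\Sigma\times\R^{\deg\nu}\times N$ with the metric
\begin{equation}\label{model}
g=\sum_i\varepsilon_i\frac{p'(\lambda_i)}{\nu(\lambda_i)}\,dx_i^2-\sum_a\frac{4p(a)}{b_a\nu(a)}\,|d\omega_a|^2+\sum_c\varepsilon_{i(c)}\Res_{t=c}\frac{p\,Z_c^2}{\nu}+h\,p(A).
\end{equation}
The tensor $L$ is the direct sum of $A$ and the operator given by
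\begin{equation}\label{modelL}
dx_i\circ L=\lambda_i\,dx_i,\qquad d\omega_a\circ L=a\,d\omega_a,\qquad Z_c\circ L=tZ_c \bmod (t-c)^{k_c}.
\end{equation}
The poles at $\lambda_i=c$ cancel, and the formulas are to be read after this cancellation.

\begin{Th}\label{thA}
\begin{enumerate}
\item[\rm(i)] Every model is a smooth pair, and $\Sigma$ is diffeomorphic to a product of lines and standard spheres of dimension at least two.
\item[\rm(ii)] The universal cover of every pair on a closed connected manifold is a model. The deck transformations act by maps $x_i\mapsto\pm x_i+\mathrm{const}$ preserving $\lambda_i$, orthogonal maps of the spheres $S^{k_a}$, maps $y_c\mapsto\pm y_c+\mathrm{const}$, and automorphisms of $(N,h,A)$.
\end{enumerate}
\end{Th}

So the pairs on closed manifolds are exactly the compact quotients of the models. The case $\ell=0$ is affine equivalence. Riemannian models have no crossing values. If $N$ is closed and, whenever $J_{i(c)}=\R$, the function $\theta_c$ shares a period with $\lambda_{i(c)}$, then the model descends to a product of spheres, a torus and $N$.

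\begin{Ex}
Let $\ell=2$, let all four endpoints have the same focal value $a$, and let $k_a=0$. Then $\Sigma=S^2$ and \eqref{model} is a Liouville metric, such as that of a triaxial ellipsoid. Adding one crossing value with $k_c=1$ gives a Lorentzian pair on $S^2\times S^1$, whose operator has a Jordan block where $\lambda_{i(c)}=c$.
\end{Ex}

\subsection{Applications: eigenvalues and topology}

The global ordering of eigenvalues is a basic tool in the Riemannian theory \cite{M03b}. It fails for indefinite metrics on open manifolds, but compactness restores it.

\begin{Cor}\label{order}
Let $\rho_1\le\rho_2\le\dots$ be the real eigenvalues of a pair on a closed connected manifold. Then $\max\rho_j\le\min\rho_{j+1}$, and only finitely many numbers occur as multiple eigenvalues. In particular, the Jordan blocks with non-constant eigenvalue described in \cite{BM} occur on no open subset.
\end{Cor}

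\begin{Th}\label{thB}
A closed connected manifold $M$ carries geodesically, but not affinely, equivalent metrics of some signature if and only if it is diffeomorphic to $(\Sigma_0\times P)/\Gamma$. Here $P$ is a simply connected pseudo-Riemannian manifold, $\Gamma\subset\Isom(\Sigma_0)\times\Isom(P)$ acts freely and properly discontinuously, and one of the following holds:
\begin{enumerate}
\item $\Sigma_0=S^m$ with $m\ge2$, and the representation $\Gamma\to O(m+1)$ is reducible;
\item $\Sigma_0=\R$, and the image of $\Gamma$ in $\Isom(\R)$ is discrete and infinite.
\end{enumerate}
A simply connected $M$ therefore carries such metrics if and only if it is diffeomorphic to $S^m\times P$ with $m\ge2$.
\end{Th}

The proof of Theorem \ref{thA}(ii) follows the level hypersurfaces of one eigenvalue. They are compact and carry a natural measure whose total mass does not depend on the level (Section \ref{secleaves}). Finiteness of this mass determines how they can degenerate (Section \ref{secends}). A developing map then gives the model (Section \ref{secglobal}).

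\section{The basic blocks and proof of Theorem \ref{thA}(i)}

We use the fact that
\[
I_t=g(\adj(t-L)\,\cdot,\cdot)
\]
is a first integral of the geodesic flow for every $t$, see \cite{MT} and \cite[\S2]{BM}. Recall that a quadratic integral on a connected manifold is determined by its $2$-jet at a point. If $t$ is an eigenvalue, then $I_t$ has rank at most one, and $I_t\neq0$ exactly when $t$ has geometric multiplicity one. If $t$ is simple, then $I_t=\chi'(t)g$ on its eigenline.

\begin{Lemma}\label{lemcross}
Let $L$ be $g$-selfadjoint, and let $L(q)$ be one Jordan block with real eigenvalue $c$. Near $q$ there is a smooth isomorphism $V:TM\to\R[t]/(\chi)$ satisfying \eqref{cross}, unique up to sign, and $I_\rho=\varepsilon V(\rho)^2$ for every eigenvalue $\rho$. If $\chi=(t-c)^k(t-\lambda)$ near $q$, then \eqref{main} holds if and only if $(g,L)$ is a crossing block.
\end{Lemma}

\begin{proof}
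A cyclic vector field gives an isomorphism with $V\circ L=tV$. Since $L$ is selfadjoint, $g=\sum\Res(\alpha V^2/\chi)$ for an invertible $\alpha\in\R[t]/(\chi)$. Multiply $V$ by $\sqrt{\varepsilon\alpha}$, where $\varepsilon$ is the sign of $\alpha(c)$ at $q$. Uniqueness holds because $\pm1$ are the only continuous square roots of $1$ near $q$. The formula for $I_\rho$ holds because $\adj(\rho-L)$ is multiplication by $\chi/(t-\rho)$.

For the last statement write $V=\xi+(t-\lambda)\beta$ with $\deg\beta<k$, and assume \eqref{main}. We must show that $\xi$ and $\beta$ are closed and that $d\lambda\wedge\xi=0$. In the interior of $\{\lambda=c\}$ the tensor $L$ is parallel, and hence so is $V$. Where $\lambda\ne c$, the factors of Theorem \ref{split} are
\[
h_1=\frac{\varepsilon\,\xi^2}{(\lambda-c)^{2k}},\qquad h_2=\varepsilon\Res_{t=c}\frac{Z^2}{(t-c)^k},\qquad Z=\beta+\frac{\xi}{t-\lambda}\bmod(t-c)^k .
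\]
So $\xi$ and $\lambda$ come from the one-dimensional factor. The form $Z$ is determined up to sign by the parallel pair $(h_2,L_2)$, so it is parallel on the second factor. This proves our identities on a dense set, and hence everywhere. The same formulas show that a crossing block satisfies \eqref{main} on a dense set.
\end{proof}

\begin{Lemma}\label{lemscalar}
Let $(g,L)$ be a pair of dimension at least two with $L(q)=0$. Along a geodesic from $q$ with velocity $v$ we have, in a parallel frame,
\begin{equation}\label{ranktwo}
L=v\otimes W^\flat+W\otimes v^\flat,\qquad W=\int\Lambda\,ds .
\end{equation}
Suppose that $g$ is definite and the germ of $L$ at $q$ is non-zero. Then the pair is polar near $q$ if $\Lambda(q)=0$, and focal if $\Lambda(q)\neq0$.
\end{Lemma}

\begin{proof}
Integrating \eqref{main} gives \eqref{ranktwo}. We may assume $g>0$ and $|v|=1$. Since $L-\tr L$ defines a coefficient of $I_t$, the field $(L-\tr L)v$ is a Jacobi field. It equals the normal component $W^\perp$, and its initial derivative is $\Lambda(q)^\perp$.

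If $\Lambda(q)=0$, then $W^\perp=0$, so $L=\lambda\,\partial_r\otimes dr$ in polar coordinates. Where $\lambda\neq0$, Theorem \ref{split} gives $\lambda=\lambda(r)$ and $g=dr^2+|\lambda(r)|h$ with $h$ independent of $r$. As $g$ is non-degenerate, $\lambda$ does not vanish for small $r>0$. Letting $r\to0$ shows that $h$ is round and that $\lambda/r^2$ has a non-zero limit. Since $\lambda=\tr L$ is smooth, it is a smooth function of $r^2$. This gives \eqref{polar}.

Let $\Lambda(q)\neq0$. In normal coordinates $x$ and a radially parallel frame, $L=xw^\top+wx^\top$, where $w$ is smooth and $w(0)=\Lambda(q)$. The eigenvalues are $\lambda_1\le0\le\lambda_2$ and $k$ further zeros, with
\[
\lambda_1+\lambda_2=2s,\qquad \lambda_1\lambda_2=-|z|^2 .
\]
Here $s=\langle x,w\rangle$, and $z/|w|$ is the projection of $x$ to $w^\perp$, written in an orthonormal frame. The functions $(s,z)$ are local coordinates.

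By Theorem \ref{split}, the set $\{0<|\lambda_1|,|\lambda_2|<\delta\}$ is the product of a rectangle and $S^k$, with metric
\[
\sum_i\frac{p'(\lambda_i)}{f_i(\lambda_i)}\,d\lambda_i^2-\lambda_1\lambda_2\,h .
\]
On the two halves of the axis $z=0$ we have $|d\tr L|^2=f_i(2s)/2s$. So $f_1$ and $f_2$ are restrictions of one smooth function with a simple zero. If $k\ge1$, the block of $0$ at the other points of the axis is polar by the first case, so $h$ is the round metric required by \eqref{polar}. Thus the complement of the axis is isomorphic to that in a focal block. The isomorphism extends continuously to a local isometry of metric spaces, which is smooth by the Myers--Steenrod theorem.
\end{proof}

\begin{Rem}\label{remT}
Let $T$ be a rational function with constant coefficients, finite and non-zero on the spectrum of a block. Then $(gT(L),L)$ is locally a block of the same type. For a parallel block this is clear. For a polar or focal block, replace $f$ by $f/T$. For a crossing block, replace $V$ by
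\[
\sqrt{|T(t)|}\,V=\sqrt{|T(\lambda)|}\,du+(t-\lambda)\beta,
\]
where $\beta$ is again closed.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{thA}(i)]
Near a point of the model, group the terms of \eqref{model} according to the eigenvalues at that point. Let $p_1$ be the product of the $t-\lambda_j$ that do not belong to a given group. The group has the form $h_1T(L)p_1(L)$, with $T$ as in Remark \ref{remT} and $h_1$ one of the four blocks. At an end value this is \eqref{polar}. Where $\lambda_i=c$ it is \eqref{cross} with $V=(t-\lambda_i)Z_c$, because the residue of $pZ_c^2/\nu$ at $t=\lambda_i$ is $p'(\lambda_i)\,dx_i^2/\nu(\lambda_i)$. Where $\lambda_i\ne c$, the closed form $Z_c$ gives coordinates on a flat parallel block. By Remark \ref{remT} and Theorem \ref{split}, the model is a smooth pair.

Divide the indices $i$ into maximal strings linked by focal values. Then $\Sigma$ is the product of the corresponding factors. Consider a factor that is not a line. Its smooth structure depends only on the germs of the $\lambda_i$ at the endpoints, so we may change $\lambda_i$ inside $J_i$. If the two end values of $\lambda_i$ differ, make $\lambda_i'\neq0$ inside. If they agree, give $\lambda_i$ a single non-degenerate critical point inside. We then treat its critical value as a further end value $a$ with $k_a=0$, where $\omega_a=\pm1$ labels the two halves of $J_i$.

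The $\lambda_i$ of the string now interlace its end values. Forming $p$ from this string only, the elliptic coordinate formula
\begin{equation}\label{sphere}
(x,\omega)\longmapsto\Bigl(\sqrt{p(a)\big/\textstyle\prod_{b\neq a}(a-b)}\;\omega_a\Bigr)_a\in\bigoplus_a\R^{k_a+1}
\end{equation}
is a diffeomorphism onto the unit sphere.
\end{proof}

\section{Proof of Theorem \ref{thA}(ii): level sets of the eigenvalues}\label{secleaves}

From now on $M$ is closed and connected. Norms, distances and areas refer to an auxiliary Riemannian metric. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ denote estimates up to positive constants.

We use two known results. First, the non-real eigenvalues of $L$ and their multiplicities are constant \cite[\S1.4]{BM}. Second, the ordered roots of a monic polynomial with smooth coefficients and only real roots are locally Lipschitz (Bronshtein \cite{Bro}, see also \cite{PR}). Hence \emph{the ordered real eigenvalues of $L$ are Lipschitz functions on $M$}.

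\subsection{Multiple eigenvalues do not move}

\begin{Lemma}\label{nomove}
An ordered real eigenvalue $\rho$ satisfies $d\rho=0$ almost everywhere on the set where it is multiple.
\end{Lemma}

\begin{proof}
Otherwise there is a set of positive measure on which a fixed group of $k\ge2$ consecutive eigenvalues coincide, differ from the others, and have non-zero differential. Let $U\subset M$ be the open set where this group is separated from the other eigenvalues. In this proof $g$, $L$ and $\Lambda$ refer to the corresponding factor on $U$. Put
\[
\mu=\tfrac1k\tr L,\qquad \cN=L-\mu,\qquad D=\tr\cN^2,\qquad B=\nabla\Lambda .
\]
By \eqref{main}, $d\tr L^2=4(L\Lambda)^\flat$ and $dD=4(\cN\Lambda)^\flat$. The symmetry of the Hessian of $\tr L^2$ gives $BL=LB$.

Let $G\subset U$ be the set where $D$ vanishes to infinite order. It contains the density points of $\{D=0\}$, so $G'=G\cap\{\Lambda\neq0\}$ has positive measure. On $G$ the operator $\cN$ is nilpotent, and $\cN\Lambda$ vanishes together with its derivative. Thus
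\[
\cN B+g(\Lambda,\Lambda)+\bigl(1-\tfrac2k\bigr)\Lambda\otimes\Lambda^\flat=0 .
\]
Since $\cN B$ is nilpotent, the trace gives $g(\Lambda,\Lambda)=0$. On $G$ we therefore have
\begin{align}
B\cN&=\bigl(\tfrac2k-1\bigr)\Lambda\otimes\Lambda^\flat,\label{BN}\\
\nabla_w\cN^j&=\cN^{j-1}w\otimes\Lambda^\flat+\Lambda\otimes(\cN^{j-1}w)^\flat-\tfrac{2j}k\,g(w,\Lambda)\,\cN^{j-1}.\label{DN}
\end{align}

Let $j$ be minimal such that $\cN^j=0$ on a subset of $G'$ of positive measure. At almost every point of this subset, \eqref{DN} vanishes and $\cN^{j-1}\neq0$. Taking $w\perp\Lambda$ shows that $\cN^{j-1}$ is proportional to $\Lambda\otimes\Lambda^\flat$. Taking a general $w$ then gives $j=k$. Consequently
\[
\cN^{k-1}=\phi\,\Lambda\otimes\Lambda^\flat\quad\text{on }G',
\]
with $\phi$ continuous and almost everywhere non-zero.

By Sard's theorem, there is $x_0\in G'$ with $\phi(x_0)\neq0$ such that $\mu(x_0)$ is a regular value of $\mu|_U$. The set $G_0=\{x\in G:\chi_x=\chi_{x_0}\}$ is compact and lies in $G'$. Near a maximum point of $|\phi|$ on $G_0$, choose a vector field $w$ on the factor with $g(w,\Lambda)=1$, and put $v=\cN w$.

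Since the eigenvalues are real and Lipschitz, $|d\tr\cN^3|\lesssim D$. Also $d\tr\cN^3=6(\cN^2\Lambda)^\flat-3D\,d\mu$. Hence
\[
|v(D)|=4|g(\cN^2\Lambda,w)|\lesssim D,
\]
and the flow of $v$ preserves $G$. On $G$ we have $v(\mu)=0$, so the flow preserves $G_0$. Along it, \eqref{BN} and \eqref{DN} give
\[
\nabla_v\Lambda=\bigl(\tfrac2k-1\bigr)\Lambda,\qquad \nabla_v\cN^{k-1}=2\phi\,\Lambda\otimes\Lambda^\flat .
\]
So $v(\phi)=4(1-\frac1k)\phi$, which is impossible at a positive maximum of $|\phi|$.
\end{proof}

\subsection{Leaves and their invariant measure}

Call a real eigenvalue $c$ of $L(q)$ \emph{tame} if its block is a crossing block. Simple eigenvalues are tame. For a tame eigenvalue write $\chi=(t-c)^k(t-\lambda(u))\chi_2$. Theorem \ref{split} and Lemma \ref{lemcross} give
\begin{equation}\label{measure}
I_\lambda=\varepsilon\,\chi_2(\lambda)^2du^2,\qquad \vol_g=|\chi_2(\lambda)|\,du\cdot m,\qquad m=|\chi_2(c)|^k\,dy_0\cdots dy_{k-1}\vol_{h_2}.
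\end{equation}

A \emph{leaf} is a closed connected hypersurface $S$, together with a number $\lambda(S)$, such that $\lambda(S)$ is tame at each point of $S$ and $S$ is locally the corresponding level set of $u$. The multiplicity of $\lambda(S)$ is constant on $S$. The measure $m=\vol_g/|I_\lambda|^{1/2}$ on $S$ does not depend on the coordinates.

The field $\partial_u=V^{-1}(1)$ is defined near $S$ up to sign. Its flow moves $S$ through leaves, and \emph{it preserves both $m$ and the polynomial $\hat\chi=\chi/(t-\lambda)$}. So the leaves form a one-dimensional manifold, whose boundary points are the one-sided leaves. A \emph{family} is a component of this manifold on which $\lambda$ is not constant. All two-sided leaves of a family have the same finite mass $m(S)$.

\begin{Lemma}\label{exists}
If an eigenvalue $\lambda$ is simple at $q$ and $d\lambda(q)\ne0$, then $q$ lies on a leaf $S$ of a family, with $\lambda(S)=\lambda(q)$.
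\end{Lemma}

\begin{proof}
Let $t=\lambda(q)$. Consider the set where $t$ is the value of a simple eigenvalue with non-zero differential, and let $S$ be its component through $q$. The function $\chi'(\lambda)\,g(d\lambda,d\lambda)=\varepsilon(d\lambda/du)^2$ is a non-zero constant on $S$. Since $|d\lambda|$ is bounded, $|\chi'(t)|$ is bounded away from zero on $S$. So at a limit point of $S$ the eigenvalue is still simple, and its differential is still non-zero. Hence $S$ is closed.
\end{proof}

The following statement will be proved by induction on $\dim M$.

\begin{Prop}\label{box}
We have $\chi=\chi_0\prod_{i=1}^\ell(t-\lambda_i)$, where $\chi_0$ has constant coefficients and the $\lambda_i$ are continuous, real and non-constant. The ranges of the $\lambda_i$ have disjoint interiors, and $(\lambda_1,\dots,\lambda_\ell)$ maps $M$ onto the product of these ranges.
\end{Prop}

This factorisation is unique up to order, since $\chi_0$ is the greatest common divisor of the polynomials $\chi_x$, $x\in M$. If all eigenvalues are constant there is nothing to prove. Otherwise a family exists by Lemmas \ref{nomove} and \ref{exists}.

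Fix any family, and let $E$ be the union of its leaves. It is open. The compact connected set of polynomials $\cX=\hat\chi(S)$ does not depend on the leaf $S$. If $\lambda(S)$ is multiple, it is a root of every member of $\cX$. This happens for finitely many values only, so $\lambda$ is simple on some leaf. By Theorem \ref{split}, that leaf carries a pair with characteristic polynomial $\hat\chi$. The induction hypothesis gives
\[
\hat\chi=\chi_0\prod_j(t-\mu_j).
\]
Since the multiplicity of $\lambda(S)$ is constant on each leaf,
\begin{equation}\label{disjoint}
\text{$\lambda(E)$ is disjoint from the ranges of the $\mu_j$.}
\end{equation}
Thus, on $\bar E$, the functions $\lambda$ and $\mu_j$ are the roots of $\chi/\chi_0$ taken in a fixed order. In particular they are well defined and continuous on $\bar E$, and distinct leaves of the family are disjoint.

Put $\Delta=\prod_j(\lambda-\mu_j)$. By \eqref{measure}, the formula
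\begin{equation}\label{tau}
I_\lambda=\varepsilon\,\Delta^2\,d\tau^2
\end{equation}
defines a constant sign $\varepsilon$ and a smooth length element $d\tau$ on the family. The integral $\int_S|\Delta|\,dm$ over a two-sided leaf depends only on $\lambda(S)$. As a function of $\lambda$ it is continuous and positive on the closure of $\lambda(E)$. Hence
\begin{equation}\label{volume}
\text{the volume swept out by an arc of the family is $\asymp$ its $\tau$-length.}
\end{equation}
So the family is a circle or an interval of finite length. It remains to understand its open ends.

\section{Proof of Theorem \ref{thA}(ii): the ends of a family}\label{secends}

Consider an open end, and let $\tau\in(0,\tau_1)$ be the distance to it. The \emph{tail} $E^*$ is the union of these leaves; we decrease $\tau_1$ when needed. Let $Y$ be the set of limits of sequences in $E^*$ with $\tau\to0$. It is compact, connected and disjoint from $E$.

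The function $\lambda$ has a limit at the end. Indeed, if it oscillated, the Lipschitz bound would put balls of a fixed radius into arbitrarily short tails, against \eqref{volume}. We normalise the limit to be $0$, and let $k$ be the multiplicity of $0$ as a root of $\chi_0$.

By \eqref{disjoint}, at most one $\mu_j$ takes the value $0$. If there is one, we call it $\mu$. Replacing $L$ by $-L$ if necessary, we then have $\lambda<0\le\mu$ on $E$. Since $\hat\chi(Y)=\cX$, the function $\mu$ vanishes at some but not all points of $Y$. If there is no such $\mu_j$, we regard the condition ``$\mu\neq0$'' as always satisfied.

Near $q\in Y$ we may work on the block of the eigenvalue $0$, because the leaves contain the directions of the other factor. The block has dimension $d=k+1$ if $\mu(q)\ne0$, and $d=k+2$ if $\mu(q)=0$. For its geodesics and its integrals, \eqref{tau} gives
\begin{equation}\label{speed}
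\varepsilon I_\lambda(\dot\gamma)\asymp\dot\tau^2\quad\text{if }\mu(q)\neq0,\qquad
\varepsilon I_\lambda(\dot\gamma)\asymp(\mu-\lambda)^2\dot\tau^2\quad\text{if }\mu(q)=0
\end{equation}
inside $E^*$. Let $j$ be minimal with $L(q)^j=0$ on the block, and put $Q(v)=g(L^{j-1}v,v)$ for $v$ at $q$. Along the geodesic with initial velocity $v$,
\begin{equation}\label{fromq}
I_t(\dot\gamma)=t^{d-j}\bigl(Q(v)+O(|t|\,|v|^2)\bigr).
\end{equation}
Finally, let $H$ be the open subset of $Y$ where $0$ has geometric multiplicity one.

\subsection{Points of geometric multiplicity one}

\begin{Lemma}\label{fast}
Let $\mu(q)=0$, and suppose that $w=\int_0^\tau|\lambda|^{-e/2}d\tau$ is finite for some $e\ge0$. Then there is no sequence of geodesics of the block, with bounded speed and starting at points $x\in E^*$ tending to $q$, on which $|I_t|\gtrsim|t|^e$ uniformly for small $t$. In particular, $\mu\neq0$ on $H$.
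\end{Lemma}

\begin{proof}
Let $r$ be the distance from $x$ to $q$. For times $|s|\le r$ we have $\mu-\lambda\lesssim r$, so $|\dot w|\gtrsim1/r$ by \eqref{speed}. Follow the geodesic for time $r$ in the direction of increasing $w$. It stays in the tail, and $w$ increases by an amount independent of $r$. This contradicts $w\to0$ at $q$. For the last claim take $e=0$.
\end{proof}

\begin{Lemma}\label{horizon}
The set $H$ is a smooth hypersurface, and locally the tail fills at least one of its sides. If $k\ge1$, then $|I_0|$ is bounded away from zero on the union of $H$ and the leaves with $\lambda=0$. In particular, if $k\ge1$, then $H=Y$ or $H=\emptyset$.
\end{Lemma}

\begin{proof}
Near $q\in H$, the function $\lambda$ on the tail is the trace of the block. By Lemma \ref{lemcross}, the leaves are integral hypersurfaces of a smooth non-vanishing form $\xi=V(\tr L)$, and $|\xi|\asymp|d\tau|$. So, from any point of the tail near $q$, a transversal curve reaches $Y$ quickly in one direction and stays in the tail for a definite time in the other. It follows that, near $q$, the set $Y$ is one hypersurface, to which the leaves converge smoothly from one or both sides. By Fatou's lemma,
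\begin{equation}\label{fatou}
\int_H|I_0|^{-1/2}\,d\mathrm{area}\lesssim m(S)<\infty .
\end{equation}

Let $k\ge1$ and $H\neq\emptyset$; we now work on $M$. As $0$ is an eigenvalue on the tail, $I_0=\pm K^2$ there, locally near $H$. Here $K$ is a Killing $1$-form, smooth up to $H$ and conormal to $H$. The restriction of $\nabla K$ to $TH$ is both symmetric and skew, so it vanishes. Thus $H$ is totally geodesic, and $\nabla K=\beta\wedge\zeta$, where $\zeta=K/|K|$ and $\beta$ is a covector on $H$.

The second derivatives of $K$ are linear in $K$ with bounded coefficients. So
\[
\nabla^2_{v,v}I_0=\pm2(\nabla_vK)^2+O(|K|^2|v|^2).
\]
The $2$-jet of $I_0$ is bounded and nowhere zero on $M$. Therefore $|\beta|\asymp1$ at the points $x\in H$ where $|K|$ is small.

Along a geodesic of $H$ from $x$ with velocity $v$, the form $K$ is a multiple $\phi$ of the parallel transport of $\zeta$. We have $\phi(0)=|K(x)|$ and $\dot\phi(0)=\beta(v)$, and the Jacobi equation gives $|\ddot\phi|\lesssim|v|^2|\phi|$. If $\beta(v)\ge0$ and $|v|\le r_0$, with $r_0$ small and fixed, then
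\[
0<\phi\le2\bigl(|K(x)|+\beta(v)\bigr)\quad\text{on }[0,1].
\]
The geodesic stays in $H$, because $Y$ is closed and $K$ does not vanish. Hence
\[
\int_H|I_0|^{-1/2}\,d\mathrm{area}\ \gtrsim\int_{|v|\le r_0,\ \beta(v)\ge0}\frac{dv}{|K(x)|+\beta(v)}\ \gtrsim\ \log\frac1{|K(x)|}.
\]
By \eqref{fatou}, $|K|$ is bounded away from zero on $H$. So $H$ is closed as well as open in $Y$. The same argument, with constants independent of the leaf, applies to the leaves with $\lambda=0$.
\end{proof}

\subsection{Polar and focal points}

\begin{Lemma}\label{lempolar}
Let $k\ge1$ and $H=\emptyset$. Then $E^*$ has full measure near $Y$. At every $q\in Y$ with $\mu(q)\neq0$ the block is polar. Moreover, $\int_0|\lambda|^{-k/2}d\tau<\infty$.
\end{Lemma}

\begin{proof}
The form $I_\lambda$ tends to zero uniformly as $\tau\to0$. By Lemma \ref{horizon}, $\lambda\ne0$ on a short tail, so we may assume $\lambda<0$ there. Further,
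\[
\mathrm{area}(S)\lesssim m(S)\max_S|I_\lambda|^{1/2}\longrightarrow0 .
\]
So the indicator function of $E^*$ has zero variation in small balls centred on $Y$, and it equals $1$ almost everywhere in them. In particular, $E^*\cup Y$ is a neighbourhood of $Y$.

Let $\mu(q)\ne0$. Then $j<d$, since $q\notin H$. On the block, $\lambda=\tr L$ is smooth and has a maximum at $q$. Put $dw=|\lambda|^{-(d-j)/2}d\tau$. By \eqref{speed} and \eqref{fromq}, geodesics from $q$ satisfy
\begin{equation}\label{wdot}
\dot w^2\asymp\varepsilon'Q(v)+O(|\lambda|\,|v|^2)
\end{equation}
inside the tail, with a fixed sign $\varepsilon'$.

For almost every $v$ we have $Q(v)\neq0$, and the geodesic lies in $E^*$ at almost all small times. By \eqref{wdot}, $\tau$ is strictly monotone on every short interval spent in $E^*$. So the geodesic cannot return to $Y$, and it lies in $E^*$ for all small $s>0$. This has three consequences. The form $\varepsilon'Q$ is positive semidefinite. We can normalise $w=0$ on $Y$, and then $w\asymp s$ along the geodesic. Finally, since $|\lambda|\lesssim s^2$, we have
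\[
|\lambda|\lesssim w^2\quad\text{on the tail.}
\]

Now \eqref{wdot} and Gronwall's inequality give $w(\exp v)\lesssim|Q(v)|^{1/2}$ for all small $v$. Let $r$ be the rank of $Q$. Then $\vol\{w\le\delta\}\gtrsim\delta^r$. On the other hand, by \eqref{volume},
\[
\vol\{w\le\delta\}\asymp\int_0^\delta|\lambda|^{(d-j)/2}\,dw\lesssim\delta^{\,d-j+1}.
\]
Hence $d-j\le r-1$. But $L(q)$ has $r$ Jordan blocks of size $j$, so $d-j\ge(r-1)j$. Since $d>j$, we get $r\ge2$ and $j=1$.

So $L(q)=0$ on the block, and $Q=g$ is definite. The block is polar by Lemma \ref{lemscalar}. The last claim is the finiteness of $w$.
\end{proof}

\begin{Lemma}\label{lemfocal}
Suppose that $\mu$ exists. Then the block is focal at every $q\in Y$ with $\mu(q)=0$, and $E^*\cup Y$ is a neighbourhood of $Y$.
\end{Lemma}

\begin{proof}
We first show that $j=1$ at such a point. For $k=0$ this holds because $d=2$ and $q\notin H$. Let $k\ge1$. Then $H=\emptyset$ by Lemmas \ref{fast} and \ref{horizon}, so Lemma \ref{lempolar} applies. Some geodesic from $q$ with $Q(v)\neq0$ meets the tail arbitrarily near $q$. If $j\ge2$, it has $|I_t|\gtrsim|t|^k$ by \eqref{fromq}. This contradicts Lemma \ref{fast} with $e=k$.

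Suppose now that $q$ is a limit of points $x\in E^*$ with $\mu(x)>0$. At $x$, the plane spanned by $v$ and $W$ in \eqref{ranktwo} is the sum of the eigenlines of $\lambda$ and $\mu$. Its Gram determinant is $-\lambda\mu>0$, so it is definite.

If $k\ge1$, move $x$ towards the end along the eigenline of $\lambda$. This keeps $\mu$ fixed, so we approach polar points. Near them the sum of the generalised eigenspaces of $\lambda$ and $0$ is definite. By continuity it is definite at $x$ too.

Thus the block is definite. It has rank two at $x$, so it is focal by Lemma \ref{lemscalar}. In a focal block, the set where the lowest eigenvalue is negative is connected and does not meet $Y$. So it coincides with the tail near $q$, and $E^*\cup Y$ contains a neighbourhood of $q$.

The points of $Y$ near which $\mu$ vanishes identically on the tail form an open subset of $Y$. By what we have just proved, its complement is also open, and this complement is not empty. So there are no such points, and the first claim follows.

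The second claim is known for $k\ge1$. For $k=0$, the other points of $Y$ lie in $H$. The number of sides of $H$ filled by the tail is locally constant, and it equals two near the focal points. Since $Y$ is connected, it equals two everywhere.
\end{proof}

We have shown that an open end is of one of two kinds.
\begin{enumerate}
\item[(I)] $H=Y$, and the limit of $\lambda$ is not a value of any $\mu_j$.
\item[(II)] $E^*\cup Y$ is a neighbourhood of $Y$. At each point of $Y$ the block is polar, focal or one-dimensional. The last case occurs only if $Y$ also contains focal points.
\end{enumerate}
In case (I) the eigenvalue cannot be tame at all points of $Y$, since $Y$ would then be a leaf extending the family. In particular it is multiple. We now rule this case out.

\subsection{A family fills the manifold}

\begin{Lemma}\label{tame}
Every real eigenvalue of geometric multiplicity one is tame.
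\end{Lemma}

\begin{proof}
The description of the ends, together with \eqref{disjoint}, gives two facts about any family.
\begin{enumerate}
\item[(a)] A path starting in $\bar E$ stays in $\bar E$ as long as the continuation of $\lambda$ remains simple.
\item[(b)] If $\lambda(y)$ is multiple and of geometric multiplicity one at some $y\in\bar E$, then it is not a value of any $\mu_j$.
\end{enumerate}
Let the given eigenvalue at $q$ be $0$, of multiplicity $k+1\ge2$. Work in a small coordinate ball on which all eigenvalues of its block have geometric multiplicity one. By Lemma \ref{lemcross}, it suffices to show that at most one of them is non-zero at each point.

Let $\rho\ge\rho'$ be the two largest, and suppose that $\rho'>0$ somewhere. Choose a segment from $x_0$ to $x_1$ with $\rho(x_0)<\rho'(x_1)$. By Fubini's theorem we may assume that the conclusion of Lemma \ref{nomove} holds almost everywhere on it. Since $\rho$ is Lipschitz, almost every $t$ between $\rho(x_0)$ and $\rho'(x_1)$ is taken on the segment only at points where $\rho$ is simple and $d\rho\neq0$.

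Fix such a $t$. By Lemma \ref{exists}, the last point of the segment with $\rho=t$ lies on a leaf of a family, and $t$ is not a root of any member of its set $\cX$. After that point $\rho>t$. By (a), the segment stays in $\bar E$, with $\lambda=\rho$, until $\rho'=t$. At that moment $\hat\chi(t)=0$, a contradiction.

So the block has at most one positive eigenvalue, and likewise at most one negative eigenvalue. Let $\rho_-\le0\le\rho_+$ be its extreme eigenvalues, and suppose that both are non-zero at $x$. Follow a path from $x$ to $q$. By symmetry, we may assume that $\rho_+$ becomes multiple no later than $\rho_-$. Let $y$ be the first point where $\rho_-$ is multiple; then $\rho_-(y)=0$.

Before $y$, the eigenvalue $\rho_-$ is simple and not constant. By Lemma \ref{exists} and (a), the path from $x$ to $y$ lies in $\bar E$ for a family with $\lambda=\rho_-$. On this path $\rho_+$ is a root of $\hat\chi$ taking all values in $[0,\rho_+(x)]$. So $0$ is a value of some $\mu_j$. This contradicts (b).
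\end{proof}

\begin{proof}[Proof of Proposition \ref{box}]
By Lemma \ref{tame}, all open ends are of kind (II). So $\bar E$ is open, and $\bar E=M$. Thus $\chi=\chi_0(t-\lambda)\prod_j(t-\mu_j)$ on $M$. The ranges have disjoint interiors by \eqref{disjoint} and the induction hypothesis. Every combination of values occurs, because $\hat\chi(S)=\cX$ for all leaves and $M$ is compact.
\end{proof}

\section{Proof of Theorem \ref{thA}(ii): the universal cover}\label{secglobal}

\subsection{The data}

Number the $\lambda_i$ increasingly and put $p=\prod(t-\lambda_i)$. By Lemma \ref{exists} and the uniqueness in Proposition \ref{box}, each $\lambda_i$ is the function $\lambda$ of a family. Let $E_i$ be the union of its leaves. Then $M$ is the disjoint union of $E_i$ and the sets $Y$ of its open ends.

The \emph{end values} are the limits of the $\lambda_i$ at open ends. The \emph{crossing values} are the roots of $\chi_0$ that lie in some $\lambda_i(E_i)$. Let $k_a$ and $k_c$ be their multiplicities in $\chi_0$, and let $\nu=\prod(t-c)^{k_c}$. If two ranges touch, the common value is an end value of both by \eqref{disjoint}. At any other end value, $k_a\ge1$ and all points of $Y$ are polar.

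\emph{An end value $a$ of $\lambda_i$ is not taken on $E_i$.} For a focal value this is \eqref{disjoint}. Otherwise, suppose that $\lambda_i=a$ on a leaf. Then $I_a\not\equiv0$, which forces $k_a=1$ in the polar block. So $I_a$ and $I_{\lambda_i}$ are forms of rank one on the connected set $E_i$. They coincide on that leaf, and hence have the same sign everywhere. But near a polar point their signs are opposite, because the block is definite and $\chi'$ has opposite signs at adjacent simple roots.

By \eqref{tau}, we can therefore define a sign $\varepsilon_i$ and a length element $dx_i$ on the $i$-th family by
\begin{equation}\label{xi}
I_{\lambda_i}=\varepsilon_i\,\frac{\chi_0}{\nu}(\lambda_i)\,p'(\lambda_i)^2\,dx_i^2 .
\end{equation}
Where $\lambda_i$ is simple, this says that $g$ on its eigenline is the $i$-th term of \eqref{model}.

Consider a block, and let $p_1$ be the product of the $t-\lambda_j$ outside it. By Theorem \ref{split} and Remark \ref{remT}, the part of $g$ belonging to a polar or focal block is $h_1\cdot(p_1/\nu)(L)$, with $h_1$ of the form \eqref{polar}. Comparison with \eqref{xi} gives $\varepsilon_i(d\lambda_i/dx_i)^2=f(\lambda_i)$. In particular, the end is at finite $x_i$-distance. The comparison also gives the term with $|d\omega_a|^2$ in \eqref{model}. A one-dimensional block at a point of $Y$ has both sides in the tail, so it is a polar block with $k=0$.

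In the same way, the part of $g$ belonging to a crossing value is
\begin{equation}\label{nearc}
h_1\cdot\Bigl(\frac{p_1\,(t-c)^{k_c}}{\nu}\Bigr)(L),
\end{equation}
where $h_1$ is a crossing block with $\varepsilon=\varepsilon_i$ and $du=\pm dx_i$.

Next we check the matching conditions in (D1). The flows of the fields $\partial_u$ carry any leaf of $E_i$ to any other, and they move only the block of $\lambda_i$.

Let $a=\max\lambda_i=\min\lambda_{i+1}$, and let $Y$ be the limit set of an end of $E_{i+1}$ with value $a$. It meets $E_i$ near a focal point, and it is preserved by these flows. So it meets every leaf of $E_i$, and hence every end of $E_i$. Thus any two ends with value $a$, one from each family, meet at a focal point. Their functions $f$ therefore have the same Taylor series.

If $k_a\ge1$, the flows also preserve the metric $g/p(a)$ on the integral manifolds of the generalised $a$-eigenspace. Near an end with value $a$ these manifolds are round spheres, with metric $-4|d\omega|^2/(f'(a)\nu(a))$. Hence $b_a=f'(a)$ is the same for all such ends. It also follows that, wherever $p(a)\neq0$, the metric on the $a$-eigenspace locally has the form in \eqref{model}.

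Complete the $i$-th family by adding its open ends. The result is a circle or a compact interval. Regard the one-sided leaves as mirror points, and let $J_i$ be the orbifold universal cover. It is a compact interval, or it is $\R$ and $\lambda_i$ is periodic on it. We have obtained (D1) and (D2).

\subsection{The developing map}

Let $\widetilde M$ be the universal cover of $M$. The projection of $M$ to the completed family lifts to a map $x_i:\widetilde M\to J_i$.

For an end value $a$, consider the local maps $\omega_a$ to $S^{k_a}$ found above. They are defined where $p(a)\ne0$, they are constant along the other generalised eigenspaces, and $\sqrt{|p(a)|}\,\omega_a$ extends smoothly. Such a map exists near every point of $M$ and is unique up to $O(k_a+1)$. For $k_a=0$ it is simply a choice of a smooth square root of $|p(a)|$. So $\omega_a$ can be chosen globally on $\widetilde M$.

Let $c$ be a crossing value of $\lambda_i$. Near $\{\lambda_i=c\}$, formula \eqref{nearc} provides a form $V$, unique up to sign. Put $Z=V/(t-\lambda_i)\bmod(t-c)^{k_c}$. Where $\lambda_i\neq c$, this form is characterised up to sign by three properties: it vanishes on the other generalised eigenspaces, $Z\circ L=tZ$, and
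\[
g=\varepsilon_i\Res_{t=c}\frac{pZ^2}{\nu}
\]
on the generalised $c$-eigenspace. These are parallel conditions on the block of $c$. Every component of $\{\lambda_i\ne c\}$ has boundary points, so $Z$ is defined up to sign on all of this set, and it is closed.

On $\widetilde M$ the signs of $V$ and $Z$ can be chosen consistently. Then $V(\lambda_i)=\sigma\,dx_i$ near $\{\lambda_i=c\}$, with a locally constant sign $\sigma$. Put $\theta_c=\sigma\kappa(\lambda_i)$, where the cut-off $\kappa$ has small support and equals $1$ near $c$. The form
\[
Z-\frac{\theta_c\,dx_i}{t-\lambda_i}
\]
extends to a smooth closed form on $\widetilde M$; near $\{\lambda_i=c\}$ it is the form $dy$ of the crossing block. We write it as $dy_c$.

We have constructed a map
\[
\Phi=(x,\omega,y):\widetilde M\to X=\Sigma\times\R^{\deg\nu}.
\]
By the uniqueness statements above, it is equivariant for an action of $\pi_1(M)$ on $X$ of the form stated in the theorem. This action preserves a Riemannian metric on $X$.

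Write $\chi=\chi_X\chi_N$, where $\chi_N$ contains the roots of $\chi_0$ that are not values of any $\lambda_i$. By Theorem \ref{split}, this factorisation defines two complementary foliations. The local forms show that $\Phi$ is constant along the second foliation and is a local diffeomorphism along the first.

The Riemannian metric of $X$, pulled back to the first foliation, descends to the compact manifold $M$. Hence every path in $X$ lifts along the first foliation, from any point above its start. So this foliation is a flat Ehresmann connection for $\Phi$. Since $X$ is simply connected, $\widetilde M=X\times N$, where $N$ is a fibre, and the deck transformations preserve the product structure.

The factor on $N$ has constant trace, so it is a parallel pair $(h_2,A)$. It contributes $h_2\chi_X(A)=h\,p(A)$ to $g$, where $h=h_2\cdot(\chi_X/p)(A)$. The pair $(h,A)$ is again parallel, which gives (D4). Finally, the interior level sets of $x_i$ in $X\times N$ are connected, so $\theta_c$ is a function of $x_i$. This gives (D3). The pair is now given by \eqref{model} and \eqref{modelL}, and Theorem \ref{thA} is proved. \qed

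\section{Applications: proofs of Corollary \ref{order} and Theorem \ref{thB}}

\subsection{Proof of Corollary \ref{order}}

By Proposition \ref{box}, a multiple eigenvalue is a root of $\chi_0$ or an endpoint of the range of some $\lambda_i$. For any other real $t$, the number of real eigenvalues below $t$ varies on $M$ by at most one. If $\rho_j(x)>\rho_{j+1}(y)$, this would fail for all $t$ between these two numbers. \qed

\subsection{Proof of Theorem \ref{thB}}

If the metrics are not affinely equivalent, then $\ell\ge1$. Let $\Sigma_0$ be one of the spheres or lines in $\Sigma$, and let $P$ be the product of all the other factors of the model. The group $\Gamma=\pi_1(M)$ acts on each factor. It preserves $h$ on $N$ and a Riemannian metric on each of the others.

If $\Sigma_0=\R$, then $\Gamma$ acts on it cocompactly and preserves the non-constant function $\lambda_i$. So its image is discrete and infinite.

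If $\Sigma_0$ is a sphere, the modification of the $\lambda_i$ that precedes \eqref{sphere} can be made invariant under those reflections of the $J_i$ which come from $\Gamma$. The diffeomorphism \eqref{sphere} then makes the action orthogonal. It preserves each summand $\R^{k_a+1}$, and there are at least two summands.

Conversely, in both cases $\Sigma_0$ carries an invariant pair with non-constant trace. On $\R$, take any invariant non-constant function. On $S^m$, take the round metric and the tangential part of the orthogonal projection onto a non-trivial invariant subspace. Glue this pair to $(P,C\cdot\mathrm{Id})$ with $C$ large, and add a constant to make $L$ invertible. The resulting metrics descend to $M$. They are geodesically, but not affinely, equivalent. \qed

\end{document}
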